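\documentclass[reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}
\usepackage[colorlinks]{hyperref}

\newcommand{\Z}{\mathbf{Z}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Gl}{\mathcal G}
\newcommand{\Fl}{\mathcal F}
\newcommand{\Ql}{\mathcal Q}
\newcommand{\Rl}{\mathcal R}
\newcommand{\Ul}{\mathcal U}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\dist}{dist}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\title{Relations between toric blow-ups}
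\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Weak factorisation; toric varieties; stellar moves; Fine interior; piecewise integral projective homeomorphisms}
\subjclass[2020]{14M25, 14E05; 52B20, 57Q15, 20L05}

\begin{document}

\begin{abstract}
By a theorem of Morelli and W{\l}odarczyk, the proper equivariant birational maps between smooth toric varieties are generated by blow-ups of orbit closures.
We prove the corresponding finiteness statement for relations: in dimension $n$, every relation between such blow-ups is a consequence of relations whose length is bounded in terms of $n$ alone, and these are of finitely many local types.
A similar bound holds for syzygies of every order, and for blow-ups of strata of a normal crossing divisor.
We deduce a presentation by finitely many local relations of the groupoid of piecewise integral projective homeomorphisms, in every dimension.
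The main tool is the Fine interior of an ellipsoid, whose normal fan has singularities of bounded index.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Weak factorisation}

A smooth toric variety is described by a smooth fan. Blowing up the closure of an orbit amounts to choosing a cone with primitive generators $v_1,\dots,v_j$ and taking the star subdivision at $v_1+\dots+v_j$.

Oda conjectured in \cite{Oda} that any two smooth fans with the same support are joined by a chain of such operations and of their inverses.
Danilov proved this in dimension $3$ \cite{Danilov}. The general case is due to W{\l}odarczyk \cite{Wlo97} and Morelli \cite{Morelli}, see also \cite{AMR}.
It is the combinatorial core of the weak factorisation theorem for arbitrary varieties in characteristic zero \cite{AKMW,Wlo03}.

Much of the later work concerns the strong form of the conjecture, in which all the blow-ups have to come first.
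Da Silva and Karu proposed an algorithm for it \cite{DSK}, Adiprasito and Pak proved the version with weighted blow-ups \cite{AP}, and a proof in dimension $3$ has just appeared \cite{Oda3}.
All these results are about the existence of a factorisation.
The subject of this paper is the other half of the problem: how do two factorisations of the same map differ?

\subsection{Relations}

Consider the graph whose vertices are the smooth fans with a given support, and whose edges are the blow-ups.
Weak factorisation says that this graph is connected.
A \emph{relation} is a closed path in it. We say that a relation is a \emph{consequence} of some others if it becomes null-homotopic once discs are glued along them.

For surfaces the picture is classical. A birational morphism factors in only one way up to reordering, and all relations follow from the squares expressing that the blow-ups of two distinct points commute.
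From dimension $3$ on, the exceptional divisors no longer determine the variety, and other relations appear.

\begin{example}\label{ex:hexagon}
Subdivide the cone spanned by a basis $e_1,e_2,e_3$ at $e_1+e_2$ and then at $e_1+e_3$, or do the same in the opposite order.
The two results differ by a flop, and they become equal after one more blow-up, at $e_1+e_2+e_3$.
This is a relation of length $6$. It is the rewriting rule of the algorithm in \cite{DSK}.
\end{example}

Relations are well understood when singular models are allowed.
Those between bistellar flips of regular triangulations are given by the $2$-faces of secondary polytopes \cite{GKZ}, and those between Sarkisov links are described in \cite{Kaloghiros} and \cite[\S4]{BLZ}.
But the singularities of these models are unbounded, as the terminal quotients $\frac1r(1,a,r-a)$ already show.
Resolving them turns the relations into chains of smooth blow-ups of uncontrolled length.
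To our knowledge, it was open in every dimension $n\ge3$ whether finitely many types of relations suffice for smooth blow-ups.
We show that they do.

\begin{maintheorem}\label{thm:relations}
For each $n$ there is an integer $\ell(n)$ such that every relation between blow-ups of smooth toric varieties of dimension $n$ is a consequence of relations of length at most $\ell(n)$.
\end{maintheorem}

The bound depends neither on the number of rays nor on their coordinates.
A relation of length at most $\ell(n)$ takes place in a subfan with at most $(n+1)\ell(n)$ rays, and propagates to the rest of the fan by taking joins. So these relations are of finitely many local types; see \S\ref{sec:short}.
Thus, when an invariant of toric birational maps is defined by its values on blow-ups, its independence of the factorisation only needs to be checked on these types.

\subsection{Higher syzygies}

Theorem~\ref{thm:relations} is the first case of a statement about relations between relations, and so on.
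Let $\Sigma$ be either the support of a fan or a cone complex (see \S\ref{sec:complexes}).
We write $\Gl(\Sigma)$ for the graph of its smooth subdivisions and their blow-ups, and $d_\Sigma$ for the distance in this graph.
For $L\ge 1$, the \emph{Rips complex} $\Rl_L(\Sigma)$ is the simplicial complex whose simplices are the finite sets of vertices of $\Gl(\Sigma)$ of diameter at most $L$.

\begin{maintheorem}\label{thm:higher}
For all $n,k,L$ there is an integer $L'\ge L$ with the following property.
For every $\Sigma$ of dimension at most $n$, every continuous map from the $k$-sphere to $\Rl_L(\Sigma)$ is null-homotopic in $\Rl_{L'}(\Sigma)$.
\end{maintheorem}

For the Cayley graph of a finitely generated group, the analogous property is equivalent to being of type $F_\infty$, by Brown's criterion \cite{Brown}.

Let $D$ be a simple normal crossing divisor on a smooth variety, such that every non-empty intersection of components is connected, and let $\Sigma$ be the cone over its dual complex.
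Then $\Gl(\Sigma)$ is the graph of smooth toroidal modifications and blow-ups of strata \cite{KKMS}. So Theorem~\ref{thm:higher} bounds the relations between these blow-ups as well.

\subsection{Piecewise integral projective homeomorphisms}

A finite simplicial complex $K$ defines a smooth cone complex, in which the vertices of each simplex form a lattice basis.
A homeomorphism between two such complexes is \emph{piecewise integral projective}, or \emph{PIP}, if it is induced by an isomorphism between smooth subdivisions.
This notion is due to Thurston. In dimension one it gives Thompson's groups $F$ and $T$ \cite[\S7]{CFP}.
Every stellar move in the sense of Alexander \cite{Alexander}, that is, every stellar subdivision or its inverse, defines a PIP homeomorphism.

\begin{maintheorem}\label{thm:PIP}
The groupoid of PIP homeomorphisms between finite simplicial complexes of dimension less than $n$ has the following presentation.
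The generators are the simplicial isomorphisms and the stellar moves. The relations are of three kinds:
\begin{enumerate}
\item the composition of simplicial isomorphisms;
\item the transport of a stellar move by a simplicial isomorphism;
\item the equalities between a simplicial isomorphism and a product of at most $\ell(n)$ stellar moves.
\end{enumerate}
\end{maintheorem}

\subsection{Overview of the strategy}

As in \cite{GKZ}, \cite{Kaloghiros} and \cite[\S4]{BLZ}, we read relations off a convex space of parameters, which is divided into chambers corresponding to models.
What we need is a parameter space whose models have \emph{bounded} singularities.

Let $|\cdot|$ be the support function of a polytope. The \emph{Fine interior} of the polytope is defined by the inequalities $m(v)\le |v|-1$, where $v$ runs over the non-zero lattice vectors.
It was introduced in \cite{Fine}, and it governs canonical models in toric geometry \cite{Batyrev}.
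We apply the same definition to a Euclidean norm, that is, to an ellipsoid instead of a polytope.
The result is still a polytope, and all the cones of its normal fan have index at most $2^nn!$ (Proposition~\ref{pro:bounded}).
The proof adapts the classical volume bound for Delaunay polytopes, for which see \cite[Part~II]{DL}.

By equidistribution, this fan respects any given rational hyperplane once the norm is large enough (Proposition~\ref{pro:wall}).
The construction can therefore be glued. Our parameter space is the convex cone of piecewise quadratic positive definite functions on $\Sigma$.

When the parameter crosses a wall, each cone changes in a bounded way, but arbitrarily many cones may change at once.
Section~\ref{sec:contraction} converts such a change into short chains of blow-ups. It relies on retractions of $\Gl(\Sigma)$ that do not increase distances.
Section~\ref{sec:fine} studies the Fine interior of an ellipsoid, and the two ingredients are combined in Section~\ref{sec:proofs}.
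Theorem~\ref{thm:PIP} is proved in Section~\ref{sec:complements}, where we also say what the method does not give.

\section{Preliminaries}

We fix $n$ once and for all. Every cone has dimension at most $n$, and every constant is allowed to depend on $n$.
For toric varieties we refer to \cite{Fulton}.

\subsection{Complexes and subdivisions}\label{sec:complexes}

A \emph{cone} is a strictly convex rational polyhedral cone $\sigma$, together with a lattice $N_\sigma$ of full rank in its linear span.
Its \emph{generators} are the primitive lattice vectors on its rays. It is \emph{smooth} if they form a basis of $N_\sigma$.

A \emph{complex} is a finite conical polyhedral complex with integral structure, in the sense of \cite[Ch.~II]{KKMS}, in which two cones meet along a single common face.
Fans are complexes.
A complex is \emph{smooth} if all its cones are. A smooth complex is the same thing as a finite abstract simplicial complex, with the generators as vertices.
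A \emph{subdivision} of a complex $\Delta$ is a complex with the same underlying space, each of whose cones is a rational subcone of a cone of $\Delta$, with the induced lattice.

The letter $\Sigma$ always denotes either a complex or the support of a fan. In the second case, a subdivision of $\Sigma$ means a fan with support $\Sigma$.
Finitely many subdivisions of $\Sigma$ always have a common smooth subdivision: intersect their cones, and resolve.

Let $T$ be a smooth complex, and let $\rho\in T$ have generators $v_1,\dots,v_j$ with $j\ge2$.
The \emph{blow-up} of $T$ with \emph{centre} $\rho$ is the star subdivision at $v_1+\dots+v_j$.
The graph $\Gl(\Sigma)$, the distance $d_\Sigma$ and the complexes $\Rl_L(\Sigma)$ are as in the introduction.
If $\Delta$ is a subdivision of $\Sigma$, then $\Gl(\Delta)$ is a subgraph of $\Gl(\Sigma)$. Hence $d_\Sigma\le d_\Delta$ and $\Rl_L(\Delta)\subseteq\Rl_L(\Sigma)$.

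We use weak factorisation in the following relative form.

\begin{theorem}[\cite{Wlo97,Morelli,AMR}]\label{thm:weak}
Let $T,T'$ be smooth subdivisions of a cone $\sigma$ that induce the same subdivision of $\partial\sigma$.
Then $T$ and $T'$ are joined by a path in $\Gl(\sigma)$ along which the subdivision of $\partial\sigma$ does not change.
\end{theorem}

This form can also be read from \cite[Theorem~0.3.1]{AKMW}.
Extend $T$ to a complete smooth fan, and replace $T$ by $T'$ to get a second one.
The cones that miss the interior of $\sigma$ define a common open subset $U$ of the two complex toric varieties.
The cited theorem gives a torus-equivariant factorisation whose smooth centres are disjoint from $U$, and this is the required path.

\subsection{Bounded cones and heights}

\begin{definition}
A cone is \emph{$c$-bounded} if every linearly independent set of its generators spans a subgroup of index at most $c$ in its saturation.
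A complex is \emph{$c$-bounded} if all its cones are.
\end{definition}

There are only finitely many isomorphism classes of $c$-bounded cones.
Indeed, choose a basis of the linear span among the generators. It spans a sublattice of index at most $c$, and by Cramer's rule the other generators have coordinates of absolute value at most $c$ in this basis.

\begin{definition}
Let $\Delta$ be a complex, and let $x$ be a point of a cone of $\Delta$ with generators $u_i$.
The \emph{height} $\hgt_\Delta(x)$ is the minimum of $\sum a_i$ over all expressions $x=\sum a_iu_i$ with $a_i\ge0$.
We write $\Delta'\preccurlyeq_c\Delta$ if $\Delta'$ is a subdivision of $\Delta$ whose generators all have height at most $c$.
\end{definition}

The height does not depend on the cone containing $x$, and it is subadditive on each cone.
Consequently $\Delta''\preccurlyeq_b\Delta'\preccurlyeq_c\Delta$ implies $\Delta''\preccurlyeq_{bc}\Delta$.
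Subadditivity also gives, for a smooth complex $T$ and a vertex $W$ of $\Gl(T)$,
\begin{equation}\label{eq:height}
d_T(T,W)\le\ell\quad\Longrightarrow\quad W\preccurlyeq_{n^\ell}T,
\end{equation}
because each new generator is a sum of at most $n$ earlier ones lying in a common cone of $T$.
Note that a cone has only finitely many subdivisions of height at most $c$.

We denote by $\Rl_L(\Delta;c)$ the full subcomplex of $\Rl_L(\Delta)$ on the vertices $T\preccurlyeq_c\Delta$. Then
\begin{equation}\label{eq:nested}
\Delta'\preccurlyeq_c\Delta\quad\Longrightarrow\quad\Rl_L(\Delta';b)\subseteq\Rl_L(\Delta;bc).
\end{equation}

\section{Subdivisions of bounded height}\label{sec:contraction}

The aim of this section is Proposition~\ref{pro:contraction}. It is the special case of Theorem~\ref{thm:higher} in which all the subdivisions have bounded height over a bounded complex.
The point is that the constants do not depend on the number of cones.

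\subsection{Extending a subdivision from the boundary}

We first subdivide the interior of a cone in a way that suits all smooth subdivisions of its boundary at once.

\begin{lemma}\label{lem:collar}
Every non-zero cone $\sigma$ has a subdivision $D(\sigma)$ that contains all the proper faces of $\sigma$, and in which every cone has the form
\[
\tau+\cone(u_1,\dots,u_j),\qquad j\ge0,
\]
where $\tau$ is a proper face of $\sigma$, and the $u_i$ are lattice points in the relative interior of $\sigma$ whose classes are part of a basis of $N_\sigma/N_\tau$.
\end{lemma}

\begin{proof}
We work with subdivisions of the same shape, with one marked lattice point $u$ on each interior ray, but we only ask that the classes of $u_1,\dots,u_j$ in $N_\sigma/N_\tau$ be linearly independent.
The star subdivision of $\sigma$ at an interior lattice point is of this kind.
The \emph{multiplicity} $\mu$ of a cone is the index, in its saturation, of the subgroup of $N_\sigma/N_\tau$ spanned by these classes.
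We want to reach $\mu=1$ for all cones.

Among the cones with $\mu>1$, choose $\delta=\tau+\cone(u_1,\dots,u_j)$ with $\dim\tau$ maximal, and then with $j$ minimal.
There is a lattice point
\[
w=x+a_1u_1+\dots+a_ju_j,\qquad x\in N_\tau\otimes\R,\quad 0<a_i<1,
\]
where no $a_i$ vanishes by the minimality of $j$.
After adding an element of $N_\tau$, we may assume that $x$ is in the relative interior of $\tau$. Then $w$ is in the relative interior of $\delta$.
We take the star subdivision at $w$, and we mark $w$.

The cones that disappear are the cones $\tau_1+\gamma$ containing $\delta$, where $\gamma$ is spanned by marked points.
The class of $w$ shows that such a cone has multiplicity $\mu>1$. So $\tau_1=\tau$, by the maximality of $\dim\tau$.
This cone is replaced by the cones $\tau'+\gamma'+\cone(w)$, where $\tau'+\gamma'$ is one of its faces not containing $\delta$. There are two cases.

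If $\tau'\neq\tau$, then $x$ is not in the span of $\tau'$. So the new cone has the required shape, and $\dim\tau'<\dim\tau$.
If $\tau'=\tau$, then some $u_i$ is not in $\gamma'$. Again the new cone has the required shape, and its multiplicity is at most $a_i\mu<\mu$.

Thus each cone that disappears is replaced by finitely many cones for which the pair $(\dim\tau,\mu)$ is lexicographically smaller. Such a process terminates.
\end{proof}

Let $\Delta$ be a complex, and fix $D(\sigma)$ for each non-zero cone $\sigma\in\Delta$.
Given a smooth subdivision $S$ of a subcomplex $K\subseteq\Delta$, we define its \emph{extension} $E(S)$ as follows.
We treat the cones $\sigma\notin K$ in order of increasing dimension, so that $\partial\sigma$ is already subdivided.
Each cone $\tau+\cone(u_1,\dots,u_j)$ of $D(\sigma)$ is then cut into the cones
\[
\rho+\cone(u_1,\dots,u_j),
\]
where $\rho$ runs over the cones already constructed inside $\tau$.

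\begin{lemma}\label{lem:extension}
The extension $E(S)$ is a smooth subdivision of $\Delta$, and it has the following properties.
\begin{enumerate}
\item\label{ext:gen} Each generator of $E(S)$ is a generator of $S$ or of some $D(\sigma)$.
\item\label{ext:trans} For every subcomplex $K'\supseteq K$, the extension of $E(S)|_{K'}$ is $E(S)$.
\item\label{ext:blow} If $S'$ is a blow-up of $S$, then $E(S')$ is the blow-up of $E(S)$ with the same centre.
\end{enumerate}
\end{lemma}

\begin{proof}
The generators of $\rho$ are part of a basis of $N_\tau$, and the classes of the $u_i$ are part of a basis of $N_\sigma/N_\tau$. This gives smoothness.
Properties \eqref{ext:gen} and \eqref{ext:trans} hold by construction.

For \eqref{ext:blow} we argue one cone $\sigma\notin K$ at a time.
The centre lies in $K$, so none of the $u_i$ is among its generators.
Hence $\rho+\cone(u_1,\dots,u_j)$ contains the centre if and only if $\rho$ does.
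In that case its star subdivision is obtained by subdividing $\rho$ and adding $\cone(u_1,\dots,u_j)$ to each piece.
\end{proof}

\subsection{A contraction}

\begin{proposition}\label{pro:contraction}
For all $c,L$ there are $c'\ge c$ and $L'\ge L$ such that, for every $c$-bounded complex $\Delta$, the complex $\Rl_{L'}(\Delta;c')$ is non-empty and the inclusion
\[
\Rl_L(\Delta;c)\subseteq\Rl_{L'}(\Delta;c')
\]
is null-homotopic.
\end{proposition}

\begin{proof}
Choose one subdivision $D(\sigma)$ for each of the finitely many isomorphism classes of $c$-bounded cones, and transport it to the cones of $\Delta$ by arbitrary isomorphisms.
No compatibility is needed, since $D(\sigma)$ does not subdivide $\partial\sigma$.
There is $c'\ge c$, depending only on $c$, such that $D(\sigma)\preccurlyeq_{c'}\sigma$ for all $\sigma$.

Take a chain of subcomplexes $\Delta=K_0\supset K_1\supset\dots\supset K_m=\{0\}$, where $K_{i+1}$ is obtained from $K_i$ by removing one maximal cone $\sigma_i$.
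For a vertex $T$ of $\Gl(\Delta)$, put
\[
r_i(T)=E(T|_{K_i}).
\]
Then $r_0$ is the identity and $r_m$ is constant.
If $T'$ is a blow-up of $T$, then $T'|_{K_i}$ is either equal to $T|_{K_i}$ or a blow-up of it.
By Lemma~\ref{lem:extension}\eqref{ext:blow}, the map $r_i$ therefore does not increase the distance $d_\Delta$.
By Lemma~\ref{lem:extension}\eqref{ext:gen}, we have $r_i(T)\preccurlyeq_{c'}\Delta$ whenever $T\preccurlyeq_c\Delta$. For the same reason the constant value of $r_m$ has height at most $c'$, which gives the non-emptiness.

Now let $T\preccurlyeq_c\Delta$. We claim that
\begin{equation}\label{eq:step}
d_\Delta\bigl(r_i(T),r_{i+1}(T)\bigr)\le C,
\end{equation}
where $C$ depends only on $c$.
Put $S=T|_{K_i}$ and $S'=r_{i+1}(T)|_{K_i}$. Then $r_i(T)=E(S)$, and $r_{i+1}(T)=E(S')$ by Lemma~\ref{lem:extension}\eqref{ext:trans}.
The subdivisions $S$ and $S'$ agree on $K_{i+1}$, which contains $\partial\sigma_i$.
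Their restrictions to $\sigma_i$ have height at most $c'$. So the triple $(\sigma_i,S|_{\sigma_i},S'|_{\sigma_i})$ belongs to a finite set of isomorphism classes that depends only on $c$.

By Theorem~\ref{thm:weak}, the two restrictions are thus joined by a path of length at most some $C=C(c)$ that leaves the boundary unchanged.
Since $\sigma_i$ is maximal in $K_i$, this is also a path from $S$ to $S'$ in $\Gl(K_i)$.
Its image under $E$ proves \eqref{eq:step}.

Set $L'=L+C$. For every simplex $s$ of $\Rl_L(\Delta;c)$, the set $r_i(s)\cup r_{i+1}(s)$ is a simplex of $\Rl_{L'}(\Delta;c')$.
So the simplicial maps $r_i$ and $r_{i+1}$ are homotopic, and $r_0$ is homotopic to the constant map $r_m$.
\end{proof}

Every complex is $c$-bounded for some $c$, and every subdivision has finite height. So \eqref{eq:step} also shows the known fact that $\Gl(\Delta)$ is connected for every complex $\Delta$.

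\subsection{Carriers}

We shall apply Proposition~\ref{pro:contraction} to a complex $\Delta$ that varies from cell to cell of a parameter space.

\begin{definition}
Let $Y$ be a finite regular cell complex.
A \emph{$c$-carrier} on $Y$ assigns to each closed cell $e$ a $c$-bounded subdivision $\Delta(e)$ of $\Sigma$, in such a way that $\Delta(e')\preccurlyeq_c\Delta(e)$ whenever $e'\subseteq e$.
A continuous map $g$ from a subcomplex of $Y$ to $\Rl_L(\Sigma)$ is \emph{$(L,b)$-carried} if $g(e)\subseteq\Rl_L(\Delta(e);b)$ for every cell $e$ of this subcomplex.
\end{definition}

\begin{corollary}\label{cor:carrier}
For all $k,c,L,b$ there are $L',b'$ with the following property.
If $Y$ has dimension at most $k$ and is equipped with a $c$-carrier, then every $(L,b)$-carried map on a subcomplex of $Y$, possibly empty, extends to an $(L',b')$-carried map on $Y$.
\end{corollary}

\begin{proof}
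We extend the map over the skeleta in turn.
At a new vertex we use the non-emptiness in Proposition~\ref{pro:contraction}.
Suppose that the map is $(L_i,b_i)$-carried on the $i$-skeleton, and let $e$ be a new cell of dimension $i+1$.
By \eqref{eq:nested}, the boundary of $e$ is sent to $\Rl_{L_i}(\Delta(e);b_ic)$.
Proposition~\ref{pro:contraction} gives an extension over $e$ with values in $\Rl_{L_{i+1}}(\Delta(e);b_{i+1})$, where $L_{i+1}$ and $b_{i+1}$ depend only on $L_i$, $b_i$ and $c$.
\end{proof}

\subsection{Short paths are local}\label{sec:short}

Let $\Gamma$ be a connected subgraph of $\Gl(\Sigma)$ with at most $\ell$ edges.
Call a ray \emph{active} if it belongs to the centre of one of these blow-ups, or if it is created by one of them.
There are at most $(n+1)\ell$ active rays.
For a vertex $T$ of $\Gamma$, let $T^\circ$ be the subcomplex formed by the cones of $T$ all of whose rays are active.

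If an edge of $\Gamma$ is a blow-up $T'$ of $T$, then $T'^\circ$ is the blow-up of $T^\circ$ with the same centre.
So all the $T^\circ$ have the same support.
The \emph{type} of $\Gamma$ is the isomorphism class of the graph $\Gamma$ together with the simplicial complexes $T^\circ$ on the set of active rays.
For given $\ell$ there are finitely many types. These are the local types mentioned in the introduction.

Each cone of $T$ is uniquely of the form $\alpha+\gamma$, where $\alpha\in T^\circ$ and $\gamma$ has no active ray.
For a smooth subdivision $S$ of $T^\circ$, let $J_T(S)$ be the smooth subdivision of $T$ obtained by cutting each $\alpha+\gamma$ into the cones $\rho+\gamma$, with $\rho\in S$ and $\rho\subseteq\alpha$.
Then $J_T(T^\circ)=T$, and $J_T$ takes blow-ups to blow-ups.
For an edge as above we have $T'=J_T(T'^\circ)$, and so $J_{T'}(S)=J_T(S)$ whenever $S$ subdivides $T'^\circ$.

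\begin{lemma}\label{lem:common}
For all $j,L$ there is $L'$ such that any $j$ vertices $T_1,\dots,T_j$ of $\Gl(\Sigma)$ at pairwise distance at most $L$ have a common smooth subdivision $W$ with $d_{T_i}(T_i,W)\le L'$ for all $i$.
\end{lemma}

\begin{proof}
The $T_i$ lie in a connected subgraph $\Gamma$ with at most $jL$ edges.
Choose a common smooth subdivision $S$ of the complexes $T^\circ$ for $T\in\Gamma$, and choose paths from $T^\circ$ to $S$ in the connected graphs $\Gl(T^\circ)$.
These choices can be made once for each type. So the lengths of the paths are bounded in terms of $j$ and $L$.

Since $\Gamma$ is connected, $W=J_T(S)$ does not depend on $T\in\Gamma$.
The images of the chosen paths under the maps $J_T$ give the required bound.
\end{proof}

\section{The Fine interior of an ellipsoid}\label{sec:fine}

\subsection{The fan of a quadratic form}

Let $N$ be a lattice of rank at most $n$, and put $V=N\otimes\R$.
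Let $Q$ be a positive definite quadratic form on $V$. We write $|x|=\sqrt{Q(x)}$, and we use the same notation for the dual norm on $V^*$.
Assume that $|v|>1$ for all $v\in N\smallsetminus\{0\}$, and set
\[
P(Q)=\bigl\{m\in V^*\bigm| m(v)\le|v|-1\text{ for all }v\in N\smallsetminus\{0\}\bigr\}.
\]
For $m\in P(Q)$, let $A(m)$ be the set of those $v$ for which equality holds.

\begin{lemma}\label{lem:polytope}
The set $P(Q)$ is a polytope. It has $0$ in its interior, and it is contained in the open unit ball.
Moreover there is a finite set $A\subset N$ such that, for every $Q'$ close to $Q$, the set $P(Q')$ is cut out by the inequalities indexed by $A$, and all the other inequalities are strict on it.
\end{lemma}

\begin{proof}
If $\lambda>1$ is the shortest length of a non-zero lattice vector, then $P(Q)$ contains the ball of radius $1-1/\lambda$.

Let $m$ be the scalar product with a unit vector $e$.
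By Minkowski's theorem there is a non-zero $v\in N$ at distance at most $\frac12$ from the line $\R e$, and we may take $m(v)\ge0$.
Then $|v|\le m(v)+\frac12$, so $m$ violates the inequality indexed by $v$.
By compactness, finitely many of the inequalities already exclude the whole unit sphere.
They define a closed convex set containing $0$, which must then lie in a ball of radius less than $1$.

The right-hand sides of these finitely many inequalities are positive, and they depend continuously on $Q$.
So there is $r<1$ such that, for $Q'$ close to $Q$, they still force $|m|\le r$.
We may also assume that $\sqrt{Q'(v)}\ge\frac{1+r}2|v|$ for all $v$.
The inequalities with $|v|>2/(1-r)$ are then automatically strict.
\end{proof}

We denote by $\Fl(Q)$ the normal fan of $P(Q)$. It is the complete fan in $V$ whose cones are the $\cone A(m)$ for $m\in P(Q)$.
Put
\[
c_0=n\cdot2^n\,n!.
\]

\begin{proposition}\label{pro:bounded}
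The fan $\Fl(Q)$ is $2^nn!$-bounded. For every $Q'$ close enough to $Q$, we have $\Fl(Q')\preccurlyeq_{c_0}\Fl(Q)$.
\end{proposition}

\begin{proof}
Let $m$ be a vertex of $P(Q)$, so that $A(m)$ spans $V$.
Since $|m|<1$, the form $q(x)=Q(x)-m(x)^2$ is positive definite, and
\[
E=\{x\in V\mid |x|\le1+m(x)\}=\{x\in V\mid q(x)-2m(x)\le1\}
\]
is a ball for $q$. Let $o$ be its centre.
By the definition of $P(Q)$, the only lattice point in the interior of $E$ is $0$, and the lattice points on its boundary are those of $A(m)$.
In particular the elements of $A(m)$ are primitive.

Let $x\in A(m)\cup\{0\}$ and $u\in2N\smallsetminus\{0\}$.
Then $x+u\neq0$, so $x+u$ is not in the interior of $E$. Therefore
\[
q(x-o+u)\ge q(x-o).
\]
This says that $x-o$ lies in the Voronoi cell of the lattice $2N$ for the form $q$.
That cell is convex, and its volume is at most $2^n$ when $N$ is given covolume $1$.
So every simplex with vertices in $A(m)\cup\{0\}$ has volume at most $2^n$, and all determinants of elements of $A(m)$ have absolute value at most $2^nn!$.
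A linearly independent subset of $A(m)$ can be completed to a basis of $V$ inside $A(m)$, so the first assertion follows.

By Carath\'eodory's theorem and Cramer's rule, the same bound shows that every element of $A(m)$ has height at most $c_0$ in $\Fl(Q)$.
To prove the second assertion, it is therefore enough to show that for $Q'$ close to $Q$, each set $A(m')$ with $m'\in P(Q')$ is contained in some $A(m)$ with $m\in P(Q)$.

Otherwise there are $Q_i\to Q$ and $m_i\in P(Q_i)$ for which this fails.
By Lemma~\ref{lem:polytope} we may assume that $A(m_i)$ does not depend on $i$, and that $m_i$ converges to some $m$.
Then $m\in P(Q)$ and $A(m_i)\subseteq A(m)$, which is a contradiction.
\end{proof}

\subsection{Rational hyperplanes}

\begin{proposition}\label{pro:wall}
Let $\Ql$ be a compact set of positive definite forms on $V$, and let $\lambda\colon N\to\Z$ be linear.
For $t$ large enough and for all $Q\in\Ql$, the function $\lambda$ does not change sign on any cone of $\Fl(t^2Q)$.
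\end{proposition}

\begin{proof}
Assume that the statement fails along sequences $t_i\to\infty$ and $Q_i\in\Ql$.
We omit the index $i$ and put $\delta=1/t$.
We use the norm and the scalar product of $Q=Q_i$. These norms are uniformly equivalent.

After rescaling, we have a vector $m$ with $|m|<1$ such that
\begin{equation}\label{eq:empty}
|v|-\langle m,v\rangle\ge\delta\qquad\text{for all }v\in N\smallsetminus\{0\},
\end{equation}
with equality at two lattice points where $\lambda$ has opposite signs.
For small $\delta$ this forces $m\neq0$. Write $m=(1-\eps)e$ with $|e|=1$ and $0<\eps<1$. For every $x\in V$ we have
\begin{equation}\label{eq:split}
|x|-\langle m,x\rangle=\eps|x|+(1-\eps)\bigl(|x|-\langle e,x\rangle\bigr),
\end{equation}
and both terms on the right are non-negative.

\emph{Step 1: $\eps=O(\delta^2)$.}
Changing the sign of $\lambda$ if necessary, we may assume that $\lambda(e)\le0$.
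Let $a$ be a lattice point where \eqref{eq:empty} is an equality and $\lambda(a)\ge1$.
Then $a$ is at distance at least $r$ from the ray $\R_{\ge0}e$, for some $r>0$ independent of $i$.
By \eqref{eq:split} we have $\eps|a|\le\delta$. So $\eps\le\frac12$ for large $i$, and then $|a|-\langle e,a\rangle\le2\delta$. Hence
\[
r^2\le\bigl|a-|a|e\bigr|^2=2|a|\bigl(|a|-\langle e,a\rangle\bigr)\le4\delta|a|.
\]
It follows that $\eps\le4\delta^2/r^2$.

\emph{Step 2: a lattice point close to the ray.}
Let $U\subseteq V$ be a rational subspace of minimal dimension such that $\dist(e,U)/\delta$ is bounded along a subsequence, and pass to this subsequence.
We have $U\neq0$.
Choose a constant $C\ge1$ and vectors $f\in U$ with $|e-f|\le C\delta$.
For every non-zero linear map $\chi\colon N\cap U\to\Z$, the minimality of $U$ gives $|\chi(f)|/\delta\to\infty$.

Fix $s>0$, and let $I=[s/\delta,2s/\delta]$.
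The mean value of $\exp(2\pi\sqrt{-1}\,x\chi(f))$ over $x\in I$ has modulus at most $\delta/(\pi s|\chi(f)|)$, which tends to $0$.
By Weyl's criterion, the segments $If$ equidistribute in the torus $U/(N\cap U)$.
So there are $x\in I$ and $v\in N\cap U$ with $|v-xf|\to0$.
For large $i$ we get $|v-xe|\le3Cs$.

\emph{Step 3: the contradiction.}
As $x\to\infty$, for large $i$ we have $v\neq0$, $|v|\le3s/\delta$ and $|v|+\langle e,v\rangle\ge s/\delta$. Therefore
\[
|v|-\langle e,v\rangle=\frac{\dist(v,\R e)^2}{|v|+\langle e,v\rangle}\le9C^2s\delta
\qquad\text{and}\qquad
\eps|v|\le\frac{12s\delta}{r^2}.
\]
The constants $C$ and $r$ do not depend on $s$.
If we take $s$ with $(9C^2+12/r^2)s<1$, then \eqref{eq:split} contradicts \eqref{eq:empty}.
\end{proof}

\subsection{Piecewise quadratic forms}

\begin{definition}
Let $W$ be a smooth subdivision of $\Sigma$.
A \emph{form on $W$} is a function $Q$ on the underlying space that agrees on each cone $\tau\in W$ with a positive definite quadratic form $Q_\tau$ on $N_\tau\otimes\R$.
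It is \emph{large on $W$} if, for every $\tau\in W$, we have $Q_\tau>1$ on $N_\tau\smallsetminus\{0\}$ and $\tau$ is a union of cones of $\Fl(Q_\tau)$.
\end{definition}

A form on $W$ is also a form on every smooth subdivision of $W$.
The forms on $W$ make up a convex cone in a finite-dimensional vector space.

\begin{lemma}\label{lem:glue}
Let $Q$ be large on $W$.
The cones of $\Fl(Q_\tau)$ contained in $\tau$, for $\tau\in W$, form a $c_0$-bounded subdivision $\Fl(Q)$ of $W$.
As a subdivision of $\Sigma$, it depends only on the function $Q$.
If $Q'$ is large on $W$ and close to $Q$, then $\Fl(Q')\preccurlyeq_{c_0}\Fl(Q)$.
\end{lemma}

\begin{proof}
For $x\in\tau$, let $h_\tau(x)$ be the infimum of $\sum a_v(|v|-1)$ over all finite expressions $x=\sum a_vv$, with $a_v\ge0$ and $v$ a non-zero lattice point of $\tau$.
For every $m\in P(Q_\tau)$ we have $m(x)\le h_\tau(x)$.
Equality holds when $x\in\cone A(m)\subseteq\tau$, and such an $m$ exists because $Q$ is large.
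So $h_\tau$ is the restriction to $\tau$ of the support function of $P(Q_\tau)$.

It follows that on each face $\tau'$ of $\tau$, the fan $\Fl(Q_\tau)$ induces the decomposition into the domains of linearity of $h_\tau|_{\tau'}$.
Since $h_\tau|_{\tau'}=h_{\tau'}$, the subdivisions of the cones of $W$ are compatible.

Suppose that $Q$ is also large on $W'$.
A general point of a maximal cone $\tau\in W$ lies in the relative interior of a maximal cone $\tau'\in W'$, and these two cones have the same span and the same lattice.
The forms $Q_\tau$ and $Q_{\tau'}$ agree near that point, so they are equal.
Both constructions therefore give the same maximal cone through the point. This proves the independence of $W$.

The remaining assertions follow from Proposition~\ref{pro:bounded}.
\end{proof}

For a smooth complex $T$, let $Q_T$ be the form on $T$ for which the generators of each cone are orthonormal.

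\begin{lemma}\label{lem:large}
Let $W$ be a smooth subdivision of $\Sigma$.
\begin{enumerate}
\item\label{large:compact} For every compact set of forms $Q$ on $W$, all the forms $t^2Q$ are large on $W$ when $t$ is large enough.
\item\label{large:uniform} For each $c$ there are $t_0$ and $c_1$, independent of $\Sigma$ and $W$, with the following property.
Let $Q$ be a convex combination of forms $Q_T$, where each $T$ is smooth and $W\preccurlyeq_cT$.
Then $t^2Q$ is large on $W$ for all $t\ge t_0$, and $\Fl(t_0^2Q)\preccurlyeq_{c_1}W$.
\end{enumerate}
\end{lemma}

\begin{proof}
Identify each cone $\tau\in W$ with the positive orthant of some $\Z^j$.
Applying Proposition~\ref{pro:wall} to the coordinate functions gives \eqref{large:compact}.

In \eqref{large:uniform}, the Gram matrix of $Q_T$ on $\tau$ is positive definite, and its entries are integers between $0$ and $c^2$.
There are finitely many such matrices, so their convex hull $\Ql_j$ is a compact set of positive definite forms. It contains $Q_\tau$.
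We obtain $t_0$ by applying Proposition~\ref{pro:wall} to $\Ql_1,\dots,\Ql_n$.
By Lemma~\ref{lem:polytope} and compactness, the generators of the fans $\Fl(t_0^2q)$ for $q\in\Ql_j$ lie in a finite subset of $\Z^j$. This gives $c_1$.
\end{proof}

\section{Proofs of Theorems \ref{thm:relations} and \ref{thm:higher}}\label{sec:proofs}

\begin{proof}[Proof of Theorem~\ref{thm:higher}]
In this proof, a quantity is called \emph{controlled} if it is bounded in terms of $n$, $k$ and $L$ only.
By simplicial approximation, it suffices to treat a simplicial map $f\colon Y\to\Rl_L(\Sigma)$, where $Y$ is a triangulated $k$-sphere.

\smallskip
\emph{Step 1: passing to nested subdivisions.}
We attach a smooth subdivision $W_s$ of $\Sigma$ to each simplex $s$ of $Y$, by induction on the dimension of $s$.
For a vertex we take $W_s=f(s)$.
Otherwise $s$ has fewer than $2^{k+1}$ proper faces $s'$, and by induction the $W_{s'}$ are at controlled distance from each other.
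Lemma~\ref{lem:common} gives a common smooth subdivision $W_s$ of them, such that all the distances $d_{W_{s'}}(W_{s'},W_s)$ are controlled.
By \eqref{eq:height}, there is a controlled $c$ with
\[
W_s\preccurlyeq_cW_{s'}\qquad\text{whenever }s'\subseteq s.
\]

Let $Y'$ be the barycentric subdivision of $Y$.
For a simplex $\beta=(s_0\subset\dots\subset s_j)$ of $Y'$, put
\[
W_\beta^-=W_{s_0},\qquad W_\beta^+=W_{s_j}.
\]
Then $\beta\mapsto W^-_\beta$ is a $c$-carrier on $Y'$.
For a controlled $L_1\ge L$, the rule $s\mapsto W_s$ defines a simplicial map $f'\colon Y'\to\Rl_{L_1}(\Sigma)$ that is $(L_1,c)$-carried.

We may take $L_1$ so large that, for each simplex $s$ of $Y$, the $W_{s'}$ with $s'\subseteq s$ span a simplex of $\Rl_{L_1}(\Sigma)$.
This simplex contains both $f(s)$ and $f'(s)$. So $f$ and $f'$ are homotopic in $\Rl_{L_1}(\Sigma)$.

\smallskip
\emph{Step 2: a ball of forms.}
Let $t_0$ and $c_1$ be given by Lemma~\ref{lem:large}\eqref{large:uniform} for this $c$.
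For $y\in Y$, define $Q_y$ by interpolating linearly, on each simplex of $Y'$, between the values $t_0^2Q_{W_s}$ at the vertices.
If $y\in\beta$, then $t^2Q_y$ is large on $W^+_\beta$ for all $t\ge1$. Moreover $\Fl(Q_y)\preccurlyeq_{c_1}W^+_\beta$, so that
\begin{equation}\label{eq:boundary}
\Fl(Q_y)\preccurlyeq_{cc_1}W^-_\beta\qquad\text{for all }y\in\beta.
\end{equation}

Let $W_*$ be a common smooth subdivision of all the $W_s$.
By Lemma~\ref{lem:large}\eqref{large:compact} there is $t_1>1$ such that all the forms
\begin{equation}\label{eq:cone}
t_1^2\bigl((1-u)Q_y+uQ_{W_*}\bigr),\qquad y\in Y,\quad u\in[0,1],
\end{equation}
are large on $W_*$. Neither $W_*$ nor $t_1$ is controlled, and this will not matter.

Let $B$ be the $(k+1)$-ball obtained from $Y\times[1,t_1]$ by gluing a cone along $Y\times\{t_1\}$. We identify its boundary $Y\times\{1\}$ with $Y$.
We extend the family $Q_y$ to all $y\in B$, using the forms $t^2Q_y$ on the cylinder and the forms \eqref{eq:cone} on the cone.

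The ball $B$ is covered by finitely many closed sets, namely the cone and the sets $\beta\times[1,t_1]$.
On each of them the family is a continuous family of large forms on a fixed smooth subdivision.
By Lemma~\ref{lem:glue}, the subdivisions $\Fl(Q_y)$ are well defined and $c_0$-bounded, and each $y\in B$ has an open neighbourhood $U_y$ such that
\begin{equation}\label{eq:semicont}
\Fl(Q_z)\preccurlyeq_{c_0}\Fl(Q_y)\qquad\text{for all }z\in U_y.
\end{equation}
We shrink $U_y$ so that it misses every closed simplex of $Y'$ that does not contain $y$.

\smallskip
\emph{Step 3: a carrier on the ball.}
Fix a metric on $B$.
By descending induction we choose finite open covers $\Ul_{k+1},\dots,\Ul_0$ of $B$ and numbers $\eps_{k+1}\ge\dots\ge\eps_0>0$, with the following properties:
\begin{itemize}
\item each member $U$ of a cover has a marked point $y\in U$, and $U\subseteq U_y$;
\item every subset of $B$ of diameter less than $\eps_i$ lies in a member of $\Ul_i$;
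\item the members of $\Ul_{i-1}$ have diameter less than $\eps_i/3$.
\end{itemize}
Triangulate $B$ with simplices of diameter less than $\eps_0/3$, in such a way that the triangulation of the boundary refines $Y'$.

By induction on $i$, we choose for each $i$-simplex $e$ a member $U(e)$ of $\Ul_i$ that contains $e$, and that contains $U(e')$ for every proper face $e'$ of $e$.
This is possible because each $U(e')$ meets $e$, so that the union of all these sets has diameter less than $\eps_i$.
Let $y(e)$ be the marked point of $U(e)$, and put
\[
\Delta(e)=\Fl(Q_{y(e)}).
\]
For $e'\subseteq e$ we have $y(e')\in U(e)\subseteq U_{y(e)}$. By \eqref{eq:semicont}, the rule $e\mapsto\Delta(e)$ is therefore a $c_0$-carrier on $B$.

Corollary~\ref{cor:carrier}, applied to the empty subcomplex, now gives an $(L_2,b)$-carried map
\[
g\colon B\to\Rl_{L_2}(\Sigma),
\]
where $L_2$ and $b$ depend only on $n$ and $k$.

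\smallskip
\emph{Step 4: comparison on the boundary.}
Let $\beta$ be a simplex of $Y'$, and let $e\subseteq\beta$ be a simplex of $B$.
The set $U_{y(e)}$ meets $\beta$, so $y(e)\in\beta$.
By \eqref{eq:boundary} and \eqref{eq:nested}, we have
\[
g(e)\subseteq\Rl_{L_2}(\Delta(e);b)\subseteq\Rl_{L_2}(W^-_\beta;bcc_1).
\]
So $f'$ and $g|_Y$ are both carried, with controlled constants, by the carrier $\beta\mapsto W^-_\beta$.

Pull this carrier back to the cell complex $Y'\times[0,1]$, and apply Corollary~\ref{cor:carrier} to the map given by $f'$ and $g|_Y$ on the two ends.
We obtain a homotopy from $f'$ to $g|_Y$ in $\Rl_{L_3}(\Sigma)$, with $L_3$ controlled.
Since $g|_Y$ extends to the ball $B$, the map $f$ is null-homotopic in $\Rl_{L'}(\Sigma)$ for $L'=\max\{L_1,L_2,L_3\}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:relations}]
We prove the statement for the graph $\Gl(\Sigma)$ of every $\Sigma$ of dimension at most $n$. This includes the case of complexes.
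Let $L'$ be given by Theorem~\ref{thm:higher} for $k=L=1$, and set $\ell(n)=3L'$.

Let $X$ be the space obtained from $\Gl(\Sigma)$ by gluing a disc along each closed path of length at most $\ell(n)$.
Send each edge of $\Rl_{L'}(\Sigma)$ to a shortest path of $\Gl(\Sigma)$ with the same ends.
The boundary of a triangle is then sent to a closed path of length at most $3L'$.
So the identity of $\Gl(\Sigma)$ extends to a map from the $2$-skeleton of $\Rl_{L'}(\Sigma)$ to $X$.

Every closed path of $\Gl(\Sigma)$ is null-homotopic in this $2$-skeleton, and hence in $X$.
\end{proof}

\section{Complements}\label{sec:complements}

\subsection{Proof of Theorem \ref{thm:PIP}}

We regard finite simplicial complexes as smooth complexes. Stellar subdivisions are then blow-ups.
By definition, a PIP homeomorphism $K\to K'$ is given by an isomorphism $T\to T'$, where $T$ and $T'$ are vertices of $\Gl(K)$ and $\Gl(K')$.
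These two graphs are connected, so stellar moves and simplicial isomorphisms generate the groupoid.

Fix $K$. By a \emph{triangulation} we mean a PIP homeomorphism $T\to K$, taken up to simplicial isomorphism of the source.
Every smooth subdivision of a triangulation is a triangulation, and any two triangulations have a common smooth subdivision.

Consider a word in the generators whose value is the identity of $K$.
Using the relations of the first two kinds, we rewrite it as a closed path of triangulations $T_0,T_1,\dots,T_m=T_0$, in which consecutive terms differ by a blow-up.
A closed path of triangulations of length at most $\ell(n)$ is precisely a relation of the third kind.

Let $W$ be a common smooth subdivision of all the $T_i$.
For each $i$ choose a path $\gamma_i$ from $T_i$ to $W$ in $\Gl(T_i)$, with $\gamma_m=\gamma_0$.
Our closed path is a product of conjugates of the $m$ closed paths formed by $\gamma_i$, $\gamma_{i+1}$ and the edge between $T_i$ and $T_{i+1}$.
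Each of these lies in $\Gl(T)$, where $T$ is the coarser one of $T_i$ and $T_{i+1}$.
By Theorem~\ref{thm:relations} for the complex $T$, it is a consequence of closed paths of length at most $\ell(n)$.
\qed

\subsection{Limits of the method}

The proof gives no explicit value of $\ell(n)$, and no explicit list of relations. The constants come from Theorem~\ref{thm:weak}, applied to finitely many cones, and from the compactness argument in Proposition~\ref{pro:wall}.
We do not know whether $\ell(n)$ can be taken independent of $n$. In particular, we do not know whether the relations comparing two blow-ups of the same variety, such as the one in Example~\ref{ex:hexagon}, are already enough.

Our discs may pass through non-projective varieties, even when the given relation involves only projective ones.
Finally, they use blow-ups and blow-downs in an arbitrary order, so they do not decide the strong form of Oda's conjecture in dimension $n\ge4$.

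\end{document}
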